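\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Entropy-conjugacy for Anosov diffeomorphisms]{Bowen's entropy-conjugacy for Anosov diffeomorphisms}
\author{Claude}
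\date{Autonomous unpublished manuscript}

\begin{abstract}
Two homeomorphisms are entropy-conjugate in the sense of Bowen if they become topologically conjugate once sets of smaller dimensional entropy are discarded. We classify all transitive Anosov diffeomorphisms up to this relation.

We first show that the entropy, the dimension of the stable bundle and its orientation type are invariants. We then prove that in stable dimension one every entropy-conjugacy extends to a topological conjugacy. Finally, in every higher stable dimension we show that the three invariants are complete. For instance, an automorphism of $\T^3$ can be entropy-conjugate to an automorphism of $\T^6$, while their inverses are not entropy-conjugate.
\end{abstract}

\maketitle

\section{Introduction}

The topological entropy of a non-compact set goes back to Bowen's 1973 paper \cite{B1}. In the same paper he used it to define \emph{entropy-conjugacy}, that is, topological conjugacy outside sets of smaller entropy. He proved that this relation preserves entropy, and conjectured that entropy is a complete invariant for mixing shifts of finite type.

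For weaker relations there are many classification theorems. Adler and Weiss \cite{AW} showed that entropy classifies hyperbolic automorphisms of $\T^2$ measure-theoretically. Adler and Marcus \cite{AM} showed that mixing shifts of finite type with equal entropy are topologically conjugate on their doubly transitive points (see \cite{BBG} for countable alphabets). Buzzi \cite{Bu} and Hochman \cite{Ho} studied Borel conjugacies that discard sets which are negligible for invariant measures. For Bowen's relation, Boyle, Buzzi and McGoff \cite{BBM} proved that mixing shifts of finite type with the same entropy and the same left ideal class are entropy-conjugate.

Markov partitions do not carry Bowen's relation from shifts to Anosov diffeomorphisms. In fact no transitive Anosov diffeomorphism is entropy-conjugate to a subshift (Remark \ref{rem-shift}). Their classification is therefore a separate problem, and as far as we know it has been open even on $\T^2$. In this paper we solve it on every manifold.

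\subsection{Entropy-conjugacy and its invariants}\

Let $f$ be a homeomorphism of a compact metric space $(X,d)$. Write $B_n(x,\varepsilon)$ for the open ball of the metric $d_n(x,y)=\max_{0\le j<n}d(f^jx,f^jy)$. For $Z\subset X$, let $h^B(Z,\varepsilon)$ be the infimum of those $s>0$ for which $Z$ has countable covers $\{B_{n_i}(x_i,\varepsilon)\}$ with $\sum_ie^{-sn_i}$ arbitrarily small. The \emph{Bowen entropy} of $Z$ is $h^B(Z)=\lim_{\varepsilon\to0}h^B(Z,\varepsilon)$. For $Z=X$ it equals the topological entropy $h(f)$.

\begin{definition}[\cite{B1}]
Let $f:X\to X$ and $g:Y\to Y$ be homeomorphisms of compact metric spaces. An \emph{entropy-conjugacy} is a homeomorphism $\Phi:X'\to Y'$ between Borel sets $X'\subset X$ and $Y'\subset Y$ such that $f(X')\subset X'$, $g(Y')\subset Y'$, $\Phi\circ f=g\circ\Phi$, and
$$h^B(X\setminus X')<h(f),\qquad h^B(Y\setminus Y')<h(g).$$
\end{definition}

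From now on $f$ and $g$ are transitive Anosov diffeomorphisms of closed connected manifolds $X$ and $Y$. Such an $f$ is topologically mixing. It has a unique measure of maximal entropy $\mu_f$, which is mixing and has full support. Let $k(f)$ be the dimension of the stable bundle $E^s$. The \emph{orientation type} of $f$ is
$$
\tau(f)=\begin{cases}
+1,&\text{if $E^s$ is orientable and $Df$ preserves its orientations;}\\
-1,&\text{if $E^s$ is orientable and $Df$ reverses them;}\\
0,&\text{if $E^s$ is not orientable.}
\end{cases}
$$

\begin{theorem}\label{th-inv}
An entropy-conjugacy $\Phi$ from $f$ to $g$ carries $\mu_f$ to $\mu_g$. For $\mu_f$-almost every $x$, it maps the whole stable manifold $W^s(x)$ homeomorphically onto $W^s(\Phi x)$. Moreover,
\begin{equation}\label{eq-inv}
h(f)=h(g),\qquad k(f)=k(g),\qquad\tau(f)=\tau(g).
\end{equation}
\end{theorem}

The assertions about $h$ and $\mu_f$ are due to Bowen \cite{B1}.

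\subsection{Stable dimension one}\

Here entropy-conjugacy is rigid.

\begin{theorem}\label{th-rigid}
If $k(f)=1$, then every entropy-conjugacy from $f$ to $g$ is the restriction of a topological conjugacy $X\to Y$.
\end{theorem}

\subsection{Stable dimension at least two}\

Our main result is that in all other cases there are no further invariants.

\begin{theorem}\label{th-main}
If $k(f)\ge2$, then $f$ and $g$ are entropy-conjugate if and only if \eqref{eq-inv} holds.
\end{theorem}

We do not assume that $f$ or $g$ is conjugate to an algebraic map, and $X$ and $Y$ may have different dimensions.

To prove Theorem \ref{th-main} we find a ball in a stable leaf whose returns form a dense packing by disjoint smaller balls, each labelled by its return time. We arrange that the packings of $f$ and $g$ have equally many balls of each label. This step is related to the treatment of loop shifts in \cite{BBG}. We then match the packings by a label-preserving homeomorphism. The matching theorem combines the back-and-forth method of Oxtoby and Ulam \cite{OU} with that of Whyburn \cite{Wh} and Cannon \cite{Ca} for Sierpi\'nski curves.

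{\it Organization of the paper}. Theorems \ref{th-inv} and \ref{th-rigid} are proved in Section 2. Section 3 contains the matching theorem, and Section 4 the proof of Theorem \ref{th-main}. Section 5 gives examples. One lemma from Section 3 is proved in Appendix A.

\section{Properties of entropy-conjugacy}

We use the following facts from \cite{B1}. The function $h^B$ is monotone and countably stable, it is preserved by topological conjugacies, and $h^B(fZ)=h^B(Z)$. If $\mu$ is an invariant probability measure and $\mu(Z)=1$, then $h_\mu(f)\le h^B(Z)$.

\begin{lemma}\label{lem-sat}
For $E\subset X$, the set $W^s(E)=\bigcup_{x\in E}W^s(x)$ satisfies $h^B(W^s(E))=h^B(E)$. If $E$ is Borel, $fE=E$ and $h^B(E)<h(f)$, then $\mu_f(W^s(E))=0$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Let $E_j$ be the set of $y$ for which some $x\in E$ satisfies $d(f^nx,f^ny)<\varepsilon$ for all $n\ge j$. Then $W^s(E)\subset\bigcup_jE_j$. Cover $X$ by finitely many sets of $d_j$-diameter less than $\varepsilon$, say $q$ of them. The points $y\in E_j$ whose partner $x$ lies in a given ball $B_n(x_0,\varepsilon)$ are covered by $q$ balls of the form $B_n(\cdot,4\varepsilon)$. Hence $h^B(E_j,4\varepsilon)\le h^B(E,\varepsilon)$ for every $j$, which gives the first claim.

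In the second claim $W^s(E)$ is analytic and invariant, and it cannot have full measure. So it is null by ergodicity.
\end{proof}

The next lemma is a standard argument of Ma\~n\'e \cite{Ma}.

\begin{lemma}\label{lem-mane}
For every small $\varepsilon>0$ there is $\delta>0$ with the following property. If $\Gamma\subset Y$ is a continuum and both $\Gamma$ and $g^n\Gamma$ have diameter at most $\delta$, then $\diam g^m\Gamma\le\varepsilon$ for $0\le m\le n$.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be smaller than an expansivity constant. Suppose that $(\Gamma_j,n_j)$ is a counterexample for $\delta=1/j$. Passing to a subcontinuum, we may assume that $\max_{0\le m\le n_j}\diam g^m\Gamma_j=\varepsilon$, attained at $m_j$. By uniform continuity, $m_j\to\infty$ and $n_j-m_j\to\infty$. In the limit we obtain two points at distance $\varepsilon$ whose full orbits stay within $\varepsilon$ of each other. This contradicts expansivity.
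\end{proof}

\begin{proof}[Proof of Theorem \ref{th-inv}]
Replacing $X'$ by $\bigcap_{n\ge0}f^nX'$, and $Y'$ likewise, we may assume $fX'=X'$ and $gY'=Y'$. By Lemma \ref{lem-sat}, $\mu_f(X')=1$. So $\Phi_*\mu_f$ is a $g$-invariant probability measure of entropy $h(f)$. By symmetry $h(f)=h(g)$, and hence $\Phi_*\mu_f=\mu_g$.

By Lemma \ref{lem-sat} again, almost every $x$ satisfies $W^s(x)\subset X'$, $W^s(\Phi x)\subset Y'$, and $f^{n_i}x\to x$ for some $n_i\to+\infty$. Let $\Gamma$ be a compact disc in $W^s(x)$ containing $x$. Then $f^{n_i}\Gamma\to\{x\}$, and continuity of $\Phi$ at $x$ gives $\diam g^{n_i}\Phi\Gamma\to0$. By Lemma \ref{lem-mane}, $\diam g^n\Phi\Gamma\le\varepsilon$ for all large $n$. Thus $\Phi\Gamma$ lies in a compact disc of $W^s(\Phi x)$, on which the leaf topology agrees with that of $Y$. The same argument applies to $\Phi^{-1}$. So $\Phi:W^s(x)\to W^s(\Phi x)$ is a homeomorphism of leaves, and $k(f)=k(g)$.

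Let $\widetilde X\to X$ be the double cover formed by the orientations of $E^s$. Let $\widetilde f$ and $\widetilde\mu_f$ be the natural lifts. A homeomorphism of leaves transports orientations, so $\Phi$ lifts to a measure-theoretic isomorphism from $(\widetilde f,\widetilde\mu_f)$ to $(\widetilde g,\widetilde\mu_g)$. If $\tau(f)=1$, then $\widetilde f$ is not ergodic. If $\tau(f)=-1$, then $\widetilde f$ is ergodic and $\widetilde f^2$ is not. If $\tau(f)=0$, then $\widetilde X$ is connected and $\widetilde f$ is Anosov with dense periodic points. In that case $\widetilde f$ is transitive and $\widetilde\mu_f$ is its measure of maximal entropy, which is mixing. The three cases are distinct, so $\tau(f)=\tau(g)$.
\end{proof}

\begin{remark}\label{rem-shift}
By Lemma \ref{lem-sat}, the domain of an entropy-conjugacy from $f$ to any system contains a stable manifold, and hence an arc. So $f$ is not entropy-conjugate to a subshift.
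\end{remark}

\begin{proof}[Proof of Theorem \ref{th-rigid}]
We have $k(g)=1$ by Theorem \ref{th-inv}. By the Franks--Newhouse theorem \cite{Fr,Ne}, we may assume that $f$ and $g$ are hyperbolic automorphisms of tori. Then $\mu_f$ and $\mu_g$ are the Haar measures. Let $v$ and $v'$ span the stable directions. The linear flows in these directions are ergodic, and both stable eigenvalues equal $\tau(f)e^{-h(f)}$. By Theorem \ref{th-inv}, for almost every $x$,
$$\Phi(x+tv)=\Phi(x)+c_x(t)v',\qquad t\in\R,$$
where $c_x$ is a homeomorphism of $\R$.

Let $\xi$ and $\xi'$ be the partitions of the two tori into the stable segments cut out by the faces of the unit cube. Put $\zeta=\xi\vee\Phi^{-1}\xi'$. Almost every atom of $\xi$ is a finite union of atoms of $\zeta$, and these are segments. So the conditional measures of $\mu_f$ on $\zeta$ are normalized length. The same holds for $\mu_g$ on $\Phi\zeta$. Since $\Phi$ preserves conditional measures and is monotone on leaves, it is affine on almost every atom of $\zeta$.

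Thus $c_x$ is piecewise affine for almost every $x$. The slope $c_x'(0)$ is $f$-invariant because the stable eigenvalues agree. So it equals a constant $s$ almost everywhere, and Fubini's theorem gives $c_x(t)=st$.

Consequently, for each character $\chi$ of $Y$, the function $\chi\circ\Phi$ is an eigenfunction of an ergodic linear flow. It is therefore a constant multiple of a character. So $\Phi$ agrees almost everywhere with an affine map, and so does $\Phi^{-1}$. These affine maps are mutually inverse conjugacies. By continuity, the first agrees with $\Phi$ on all of $X'$.
\end{proof}

\section{A matching theorem for labelled packings}

In this section $k\ge2$.

\subsection{Preliminaries from geometric topology}\

A \emph{ball} is a subset of $\R^k$ homeomorphic to $[0,1]^k$. An \emph{annulus} is a subset homeomorphic to $[0,1]^k\setminus(\frac13,\frac23)^k$. A ball is \emph{flat} if its boundary is bicollared. A compact set is \emph{cellular} if it is the intersection of a sequence of balls, each in the interior of the preceding one. A family of sets is \emph{null} if for each $\varepsilon>0$ only finitely many members have diameter greater than $\varepsilon$. We need four classical results.

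\begin{enumerate}
\item[(T-1)] \emph{Cellular approximation} (\cite{Si}; see \cite{Ar} for $k=3$ and \cite{Qu} for $k=4$). Let $\pi:U\to U'$ be a proper continuous surjection with cellular fibres between open subsets of $\R^k$. For every continuous $\varepsilon:U\to(0,\infty)$ there is a homeomorphism $\tilde\pi:U\to U'$ with $|\tilde\pi-\pi|<\varepsilon$.

\item[(T-2)] \emph{Shrinking} (\cite[\S8]{Da}). Given a null family of disjoint flat balls in a bounded open set $U$, there is a continuous surjection $\R^k\to\R^k$, equal to the identity off $U$, whose fibres with more than one point are exactly these balls.

\item[(T-3)] \emph{Annulus and disc theorems} (\cite{Mo,Ki,Qu}). Let $B$ and $B'$ be flat balls in the interior of a ball $V$. Then $V\setminus\Int B$ is an annulus. Every orientation-preserving homeomorphism $B\to B'$ extends to a homeomorphism of $V$ that fixes $\partial V$ pointwise.

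\item[(T-4)] \emph{Homeomorphic measures} (\cite{OU}, \cite[Appendix 2]{AP}). Call a finite Borel measure on a ball or annulus $Q$ \emph{good} if it is non-atomic, positive on non-empty open sets, and zero on $\partial Q$. Two good measures of equal mass differ by a homeomorphism of $Q$ that fixes $\partial Q$ pointwise.
\end{enumerate}

We use (T-1) as follows. Let $\pi:V\to V'$ be a proper continuous surjection with cellular fibres between closed subsets of $\R^k$. Suppose that $\pi$ is one-to-one over a non-empty closed set $\Gamma\subset V'$, and that $V'\setminus\Gamma$ and its preimage are open in $\R^k$. Apply (T-1) over $V'\setminus\Gamma$ with $\varepsilon(x)=\min\{1,\frac12d(\pi x,\Gamma)\}$. This gives a homeomorphism $\tilde\pi:V\to V'$ that equals $\pi$ over $\Gamma$, and under which each component of $V'\setminus\Gamma$ has the same preimage as under $\pi$. We call $\tilde\pi$ a \emph{straightening of $\pi$ relative to $\Gamma$}.

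\subsection{The matching theorem}\

\begin{definition}
A \emph{labelled packing} of a ball $D$ is a null family $(D_p)_{p\in\cP}$ of disjoint flat balls in $\Int D$ with dense union, together with a partition of $\cP$ into non-empty finite sets $\cP_t$, $t\ge1$. The elements of $\cP_t$ have \emph{label} $t$. The packing is \emph{equidistributed} if, for points $x_p\in D_p$,
$$\frac1{|\cP_t|}\sum_{p\in\cP_t}\delta_{x_p}\longrightarrow\mu\qquad\text{weakly as }t\to\infty,$$
where $\mu$ is non-atomic, vanishes on $\partial D$ and on each $D_p$, and is positive on every neighbourhood of each $D_p$.
\end{definition}

\begin{theorem}\label{th-match}
Let $(D_p)_{p\in\cP}$ and $(D'_q)_{q\in\cP'}$ be equidistributed labelled packings of $D$ and $D'$, with $|\cP_t|=|\cP'_t|$ for all $t$. Suppose we are given orientation-preserving homeomorphisms $H_0:D\to D'$ and $h_{p,q}:D_p\to D'_q$, for all $p$ and $q$ with equal labels. Then there are a label-preserving bijection $p\mapsto p'$ and a homeomorphism $H:D\to D'$ such that $H=H_0$ on $\partial D$ and $H=h_{p,p'}$ on each $D_p$.
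\end{theorem}

The main tool is the following lemma, in which a single wall satisfies infinitely many exact counting conditions.

\begin{lemma}\label{lem-cut}
Let $Q$ be a rectangular box or $[0,1]^k\setminus(\frac13,\frac23)^k$, cut by a coordinate hyperplane $\Gamma$ into two balls $Q^-$ and $Q^+$. Let $Z_t\subset\Int Q$, $t\ge1$, be disjoint finite sets. Suppose that $c_t^{-1}\sum_{z\in Z_t}\delta_z\to\nu$, where $c_t>0$ and $\nu$ is good. Let $0\le a_t\le|Z_t|$ be integers with $a_t/c_t\to\alpha\in(0,\nu(Q))$. Then there is a homeomorphism $T$ of $Q$, fixing $\partial Q$ pointwise, such that $T_*\nu(\Gamma)=0$ and
$$T(Z_t)\cap\Gamma=\emptyset,\qquad|T(Z_t)\cap Q^-|=a_t\qquad\text{for all }t.$$
\end{lemma}

\begin{proof}
This is proved in Appendix A.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-match}]
Let $\mu$ and $\mu'$ be the limit measures, and put $c_t=|\cP_t|$. At each stage of the construction we have the following data.
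\begin{enumerate}
\item[(D-1)] A homeomorphism $H:D\to D'$ equal to $H_0$ on $\partial D$.
\item[(D-2)] Finitely many \emph{matched} pairs $(p,p')$ with equal labels, such that $H=h_{p,p'}$ on $D_p$.
\item[(D-3)] Finitely many \emph{pieces}, each a ball or an annulus. The pieces and the matched balls cover $D$ and have disjoint interiors.
\end{enumerate}
Each piece $V$ will satisfy two conditions.
\begin{enumerate}
\item[(C-1)] $\mu(\partial V)=\mu'(\partial H(V))=0$, and neither boundary meets an unmatched ball.
\item[(C-2)] For every $t$, the sets $V$ and $H(V)$ contain equally many unmatched balls of label $t$.
\end{enumerate}
We start with $H=H_0$ and the single piece $D$. The two operations below preserve these conditions. Both can also be performed with the roles of $D$ and $D'$ exchanged.

{\bf Step 1.} Match a ball.

Let $D_p$ be an unmatched ball in a piece $V$ that is a ball. By (C-2), $H(V)$ contains an unmatched ball $D'_{p'}$ with the same label. By (T-3), we can change $H$ in $\Int V$ so that it equals $h_{p,p'}$ on $D_p$. Declare $(p,p')$ matched, and replace $V$ by the annulus $V\setminus\Int D_p$.

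{\bf Step 2.} Cut a piece.

Let $V$ be a piece. Let $Q$ be $[0,1]^k$ or $[0,1]^k\setminus(\frac13,\frac23)^k$, whichever is homeomorphic to $V$. By (T-2) there are continuous surjections $\pi:V\to Q$ and $\pi':H(V)\to Q$ that collapse exactly the unmatched balls, map the boundaries homeomorphically onto $\partial Q$, and satisfy $\pi'H=\pi$ on $\partial V$. The collapsed balls give two systems of labelled points in $\Int Q$. With the normalization $c_t$, they equidistribute to $\pi_*(\mu|_V)$ and $\pi'_*(\mu'|_{H(V)})$. These measures have equal mass by (C-2). They are good: the fibres are null, and the preimage of a non-empty open subset of $\Int Q$ contains an unmatched ball, by density.

Call a coordinate hyperplane \emph{free} if it is null for $\pi_*(\mu|_V)$ and contains no point of the first system. All but countably many are free. If $V$ is an annulus, choose one free hyperplane through the hole of $Q$. If $V$ is a ball, choose any finite set of free hyperplanes. They divide $Q$ into balls $Q_1,\dots,Q_r$. Put $\Gamma=\bigcup_i\partial Q_i$.

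Make these cuts one at a time. At each cut, apply Lemma \ref{lem-cut} to the second system of points, with the numbers $a_t$ given by the first system, and compose $\pi'$ with the resulting homeomorphism. At the end, $\Gamma$ is null for both measures and misses both systems. Each $Q_i$ contains equally many points of each label from the two systems.

Let $\tilde\pi$ and $\tilde\pi'$ be straightenings relative to $\Gamma$. Replace $H|_V$ by $(\tilde\pi')^{-1}\tilde\pi$, and replace $V$ by the balls $\pi^{-1}(Q_i)=\tilde\pi^{-1}(Q_i)$. Conditions (C-1) and (C-2) hold for the new pieces. If $V$ is a ball and all unmatched balls in it have diameter less than $\varepsilon$, then by compactness a fine enough grid gives pieces of diameter less than $\varepsilon$.

{\bf Step 3.} Pass to the limit.

At stage $j$, match the finitely many unmatched balls in $D$ of diameter at least $1/j$. Cut each annulus into two balls as soon as it appears. Then cut all pieces into pieces of diameter less than $1/j$. Do the same from the side of $D'$, and call the resulting homeomorphism $H_j$.

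Later operations change neither the map on matched balls nor the image of a piece of stage $j$. Hence $|H_i-H_j|\le1/j$ and $|H_i^{-1}-H_j^{-1}|\le1/j$ for $i\ge j$. So $H_j$ converges to a homeomorphism $H$. Every ball of either packing is eventually matched, and $H$ has the required properties.
\end{proof}

\section{Entropy-conjugacy in stable dimension at least two}

In this section we assume \eqref{eq-inv} with $k=k(f)\ge2$, and put $\lambda=e^{h(f)}$. Each construction is made for both $f$ and $g$, and the objects for $g$ carry a prime. We use a Riemannian metric with $\|Df|_{E^s}\|\le\kappa<1$, and write $d^s$ for distance along stable leaves.

\subsection{Preliminaries for Markov partitions}\

We refer to \cite[Chapter 3]{B2}. Fix a Markov partition $\cR=\{R_i\}$ of small diameter. The associated shift of finite type is mixing and has entropy $\log\lambda$. The union of the boundaries of the rectangles is $\partial^s\cR\cup\partial^u\cR$, where
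\begin{equation}\label{eq-bdry}
f(\partial^s\cR)\subset\partial^s\cR,\qquad f^{-1}(\partial^u\cR)\subset\partial^u\cR.
\end{equation}
Choose $x_i\in\Int R_i$, with $x_1$ non-periodic and its forward orbit disjoint from these boundaries. Let $S_i$ be the stable fibre of $R_i$ through $x_i$, and let $\rho:R_i\to S_i$ be the projection along unstable fibres.

For an admissible sequence $\omega=\omega_0\omega_1\cdots$ and $y\in S_{\omega_0}$, let $\langle y,\omega\rangle$ be the unique point $x$ with $\rho(x)=y$ and $f^nx\in R_{\omega_n}$ for all $n\ge0$. It depends continuously on $(y,\omega)$, and every point of $X$ has this form. With $\sigma$ denoting the shift,
$$f\langle y,\omega\rangle=\langle\psi_{\omega_0\omega_1}(y),\sigma\omega\rangle.$$
Here $\psi_{ij}:S_i\to S_j$ are embeddings. For fixed $j$, their images cover $S_j$ and have disjoint interiors.

Using a chart of the leaf, we regard $S=S_1$ as a subset of $\R^k$. Let $a$ be an initial block of the forward itinerary $\omega^1$ of $x_1$, to be chosen below. Let $\cW$ be the set of non-empty blocks $w$ such that $w$ followed by $a$ is admissible and begins with $a$. Write $|w|$ for the length of $w$. Composing the maps $\psi_{ij}$ gives an embedding $\psi_w:S\to S$ with $\diam\psi_w(S)=O(\kappa^{|w|})$ and
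\begin{equation}\label{eq-return}
f^{|w|}\langle y,w\omega\rangle=\langle\psi_w(y),\omega\rangle\qquad\text{whenever $\omega$ begins with $a$.}
\end{equation}

We multiply elements of $\cW$ \emph{in the order of composition}. Thus $v\cdot w$ is the block $w$ followed in time by the block $v$, and $\psi_{v\cdot w}=\psi_v\circ\psi_w$. The Markov property and mixing give the following.
\begin{enumerate}
\item[(M-1)] If $\psi_v(\Int S)$ meets $\psi_w(\Int S)$ and $|v|\le|w|$, then $w=v$ or $w\in v\cdot\cW$.
\item[(M-2)] Every non-empty open subset of $\Int S$ contains some $\psi_w(S)$.
\item[(M-3)] For large $n$, the number of $w\in\cW$ with $|w|=n$ is comparable to $\lambda^n$.
\end{enumerate}
We also use the fact that forbidding one admissible block lowers the entropy of a mixing shift of finite type.

\subsection{A ball with nested returns}\

The ball below is an analogue of the nice sets of one-dimensional dynamics (see \cite{RL}). Related constructions for hyperbolic systems are in \cite{Pr,FJ}. We obtain it from a semiconjugacy of the kind used for derived-from-Anosov maps.

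\begin{proposition}\label{prop-ball}
There are a flat ball $D\subset\Int S$ and a choice of $a$ such that $\psi_w(D)\cap\partial D=\emptyset$ for all $w\in\cW$.
\end{proposition}

\begin{proof}
Use exponential coordinates $(u,v)\in E^s_{x_1}\times E^u_{x_1}$ near $x_1$, and put $U_r=\{|u|\le r,\ |v|\le r\}$. The local stable plaques are graphs over $u$, with slopes tending to $0$ near $x_1$.

Let $r$ be small. On each plaque that meets $U_{2r}$, define $\theta$ to be the map, radial in $u$, which collapses $\{|u|\le3r\}$ to the \emph{centre} $u=0$, fixes $\{|u|\ge6r\}$, and changes $|u|$ affinely in between. Let $\theta$ be the identity elsewhere in $X$. Then $\theta$ preserves each stable leaf and is supported in $U_{6r}$. On each leaf it is $4$-Lipschitz, moves points by at most $6r$, and is a uniform limit of homeomorphisms. We need no continuity across leaves.

Since $x_1$ is not periodic, the minimal time between two visits of an $(f\theta)$-orbit to $U_{6r}$ tends to infinity as $r\to0$. So for small $r$ and all $n$, the map $(f\theta)^n$ is $4\kappa^{n/2}$-Lipschitz along leaves. Therefore
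$$\Theta=\lim_{n\to\infty}(f\theta)^nf^{-n}$$
exists uniformly for $d^s$. It preserves each leaf, and
\begin{equation}\label{eq-theta}
\Theta f=f\theta\Theta,\qquad d^s(\Theta x,x)\le Cr,\qquad C=\frac{24}{1-\sqrt\kappa}.
\end{equation}

Near $x_1$ the displacement is much smaller. Fix $n$, and let $d(x,x_1)\le2Cr$. For small $r$, the points $\Theta f^{-j}x$, $1\le j\le n$, are close to $f^{-j}x_1$ and hence outside $U_{6r}$. Then $\Theta x=f^n\Theta f^{-n}x$, so $d^s(\Theta x,x)\le\kappa^nCr$. We may thus fix $r$ so small that $U_{2r}\subset\Int R_1$ and
\begin{equation}\label{eq-near}
d^s(\Theta x,x)<r/10\qquad\text{whenever }d(x,x_1)\le2Cr.
\end{equation}

Let $L=W^s(x_1)$, which is homeomorphic to $\R^k$. The map $\Theta|_L$ is proper and is a uniform limit of homeomorphisms. Hence it is onto. Its fibres are cellular, since the fibre over $y$ is a nested intersection of preimages of small balls about $y$ under approximating homeomorphisms.

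Let $Z_0$ be the set of centres. It meets each leaf in a countable set, so
$$Z=L\cap\bigcup_{n\ge1}(f\theta)^{n-1}f(Z_0)$$
is countable. We make two observations.

First, $\Theta|_L$ is one-to-one over $L\setminus Z$. Indeed, let $x\ne y$ in $L$ satisfy $\Theta x=\Theta y$. By \eqref{eq-theta}, $\Theta f^{-n}x\ne\Theta f^{-n}y$ for large $n$. For the least such $n\ge1$, the map $\theta$ identifies these two points. It therefore sends them to a centre, and $\Theta x\in Z$.

Second, if $x\in L$ and $f^{-n}x\in U_{2r}$ for some $n\ge1$, then $\Theta x\in Z$. This is because $\theta\Theta f^{-n}x$ is a centre, by \eqref{eq-near}.

In the plaque of $x_1$, choose $B=\{|u|\le r'\}$ with $r/2<r'<r$ and $\partial B\cap Z=\emptyset$. Let $D$ be the preimage of $B$ under a straightening of $\Theta|_L$ relative to $\partial B$. Then $D$ is a flat ball with $\partial D=\Theta^{-1}(\partial B)$. By \eqref{eq-theta} and \eqref{eq-near}, $\partial D$ lies in the disc $\{|u|<3r/2\}$ of this plaque, and hence so does $D$. Thus $D\subset\Int S\cap\Int U_{2r}$. By the second observation,
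\begin{equation}\label{eq-avoid}
\partial D\cap f^n(U_{2r})=\emptyset\qquad\text{for all }n\ge1.
\end{equation}

We have $\langle y,\omega^1\rangle=y$ for $y\in S$. So we can choose $a$ so long that $\langle y,\omega\rangle\in U_{2r}$ whenever $y\in D$ and $\omega$ begins with $a$. By \eqref{eq-return} with $\omega=\omega^1$, we get $\psi_w(D)\subset f^{|w|}(U_{2r})$. Now \eqref{eq-avoid} completes the proof.
\end{proof}

Write $D_w=\psi_w(D)$. This flat ball either lies in $\Int D$ or is disjoint from $D$. Put
$$\cU=\{w\in\cW:D_w\subset\Int D\}=\{w\in\cW:D_w\cap D\ne\emptyset\}.$$
By (M-1), if $D_v$ meets $D_w$ and $|v|\le|w|$, then $w=v$ or $w\in v\cdot\cU$. Hence the maximal balls $D_\ell$ with $\ell\in\cU$ are disjoint, and their indices form a set $\cL$ that freely generates the semigroup $\cU$. We call the elements of $\cL$ \emph{letters}, and view the elements of $\cU$ as \emph{words} in these letters. Length always means the length $|w|$ of the block. By (M-2), the balls $D_\ell$, $\ell\in\cL$, have dense union in $D$. In particular $\cL$ is infinite. Since $D_{v\cdot w}\subset D_v$ for $w\in\cU$, we also have
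\begin{equation}\label{eq-cancel}
v\in\cW,\quad w\in\cU,\quad v\cdot w\in\cU\quad\Longrightarrow\quad v\in\cU.
\end{equation}

Fix $b\in\cW$ with $\psi_b(S)\subset\Int D$. The \emph{sign} of $w\in\cU$ is $+1$ if $\psi_w|_D$ preserves orientation, and $-1$ otherwise. It is multiplicative.

\begin{lemma}\label{lem-count}
Let $F(z)=\sum_{\ell\in\cL}z^{|\ell|}=\sum_nF_nz^n$.
\begin{enumerate}
\item We have $F_n=O(\gamma^n)$ for some $\gamma\in(1,\lambda)$, and $F(1/\lambda)=1$. The lengths of the letters have greatest common divisor $1$.
\item If $\tau(f)=\pm1$, the sign of $w$ is $\tau(f)^{|w|}$. If $\tau(f)=0$, there are two words of equal length and opposite signs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that the block of a letter $\ell$ contains $b$ followed by $a$. Then $\ell=v\cdot w$ with $v\in\cW$ and $w\in\{b\}\cup b\cdot\cW\subset\cU$. By \eqref{eq-cancel}, $v\in\cU$, which is impossible for a letter. So letters avoid a fixed block, and $F_n=O(\gamma^n)$.

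Since $b\cdot\cW\subset\cU\subset\cW$, property (M-3) shows that the $n$-th coefficient of $1/(1-F)$ is comparable to $\lambda^n$ for large $n$. This gives the other two claims.

(2) Orient $E^s$ continuously on a product neighbourhood of $R_1$. The projection $\rho$ respects this orientation. So the sign of $w$ is the sign of $Df^{|w|}|_{E^s}$ at the points in \eqref{eq-return}. This proves the first claim.

If $\tau(f)=0$, then $\widetilde f$ is topologically mixing. Let $O$ be the non-empty open set of points $x\in\bigcap_{j<|a|}f^{-j}\Int R_{a_j}$ with $\rho(x)\in\Int D$. For large $n$, the image under $\widetilde f^n$ of one lift of $O$ meets both lifts. Generic points of these two intersections give words of length $n$ with opposite signs.
\end{proof}

\subsection{Equalizing the packings}\

The \emph{label} of a word is the pair formed by its length and its sign. We enumerate the labels that occur in order of length. The counting below is the usual one for non-overlapping patterns \cite{GO}.

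\begin{proposition}\label{prop-equal}
There are sets of words $\cK\subset\cU$ and $\cK'\subset\cU'$ with the following properties.
\begin{enumerate}
\item Distinct occurrences of members of $\cK$ in a word share no letter. So the words ending with a member of $\cK$ form a free semigroup $\cV$. It is generated by the set $\cP$ of those that contain only this one occurrence. The same holds for $\cK'$.
\item $(D_p)_{p\in\cP}$ and $(D'_q)_{q\in\cP'}$ are equidistributed labelled packings with equally many balls of each label.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the same $\gamma$ for $f$ and $g$, and fix $\gamma<\beta<\beta_1<\lambda$.

{\bf Step 1.} Construct $\cK$ and $\cK'$.

Let $G(z)$ be obtained from $N(1-\lambda z)^{-1}(1-\beta z)^{-1}$ by rounding each coefficient to a nearest even integer. By Lemma \ref{lem-count},
$$\frac{1-F(z)}{1-\lambda z}=\sum_{n\ge0}t_nz^n,\qquad t_0=1,\qquad0\le t_n=\lambda^n\sum_{j>n}F_j\lambda^{-j}=O(\gamma^n).$$
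So the $n$-th coefficient of $(1-F)G$ equals $N\sum_{j\le n}t_j\beta^{n-j}+O(\gamma^n)$, with an error constant independent of $N$. Fix $N$ large. Then the coefficients of both $(1-F)G$ and $(1-F')G$ are positive even integers of size $O(\beta^n)$.

Choose a finite set $\cL_0\subset\cL$ whose lengths have greatest common divisor $1$ and satisfy $\sum_{\ell\in\cL_0}\beta_1^{-|\ell|}>1$. If $\tau(f)=0$, include the letters of the two words in Lemma \ref{lem-count}(2). By the renewal theorem, for large $n$ there are at least $\beta_1^n$ words of length $n$ over $\cL_0$. If $\tau(f)=0$, there are that many of each sign.

Fix distinct letters $\ell_1,\ell_2,\ell_3\notin\cL_0$. For all large $m$ we can choose a set $\cK$ of words $\ell_1\cdot v\cdot\ell_2$, with $v$ a word over $\cL_0$, such that
$$K(z):=\sum_{w\in\cK}z^{|w|}=z^m(1-F(z))G(z).$$
If $\tau(f)=0$, we also require that half of the members of each length have each sign. Choose $\cK'$ in the same way, with the same $m$. Property (1) holds because $\ell_1$ occurs only at the start of a member and $\ell_2$ only at its end.

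{\bf Step 2.} Count the balls.

Let $P(z)=\sum_{p\in\cP}z^{|p|}=\sum_nP_nz^n$. Each element of $\cV$ is uniquely an arbitrary word, possibly empty, times a member of $\cK$. Hence
\begin{equation}\label{eq-gf}
\frac1{1-P}=1+\frac K{1-F}=1+z^mG.
\end{equation}
The right side is the same for $f$ and $g$. If $\tau(f)=\pm1$, the length determines the sign. If $\tau(f)=0$, the signed generating function of $\cK$ vanishes. Then so do those of $\cV$ and $\cP$, and $\cP$ has $P_n/2$ elements of length $n$ with each sign. In all cases $\cP$ and $\cP'$ have equally many elements of each label.

The function $G_1=(1-\lambda z)G$ is holomorphic for $|z|<1/\beta$, and $G_1(1/\lambda)>0$. By \eqref{eq-gf},
$$1-P=\frac{1-\lambda z}{1-\lambda z+z^mG_1}.$$
Fix $r\in(1/\lambda,1/\beta)$ and take $m$ large. By Rouch\'e's theorem, the denominator has exactly one zero $z_0$ in $|z|\le r$, and it is simple. A change of sign shows that $z_0\in(1/\lambda,r)$. Therefore
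\begin{equation}\label{eq-asym}
P_n\sim c\,z_0^{-n}\quad\text{for some }c>0,\qquad K(z_0)<\infty.
\end{equation}

{\bf Step 3.} Prove equidistribution.

No element of $\cP$ is a proper initial subword of another, so the balls $D_p$ are disjoint. They form a null family. Their union is dense by (M-2), since each $D_w$ with $w\in\cU$ contains $D_{w\cdot v}$ for $v\in\cK$.

Let $\cE$ be the set of words that contain no member of $\cK$ and contain $\ell_3$ exactly once, as the last letter. Let $E(z)$ be its generating function. For $v\in\cE$, we have $v\cdot p\in\cP$ if and only if $p\in\cP$. Thus
$$P=P^*+EP,$$
where $P^*$ counts the elements of $\cP$ that do not contain $\ell_3$. This gives $E(z)\le1$ for $0<z<z_0$, so $E(z_0)\le1$. It follows that $P^*(z_0)\le z_0^{-|\ell_3|}E(z_0)K(z_0)<\infty$. Since $P(z_0)=\infty$, we conclude that $E(z_0)=1$.

Let $\mu$ be the image of the Bernoulli measure on $\cE^{\N}$ with weights $z_0^{|v|}$ under the injective map
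$$(v_1,v_2,\dots)\longmapsto\bigcap_jD_{v_1\cdots v_j}.$$
It is non-atomic and vanishes on $\partial D$. It vanishes on each $D_p$, because $v_1\cdots v_j$ contains no member of $\cK$.

Let $v$ be a product of $j$ elements of $\cE$. Among the elements of $\cP$ with a given label of large length $n$, the proportion that begin with $v$ is $P_{n-|v|}/P_n$. By \eqref{eq-asym}, this tends to $z_0^{|v|}=\mu(D_v)$. For fixed $j$ these limits sum to $1$, and $\diam D_v=O(\kappa^j)$. This proves weak convergence to $\mu$.

Finally, let $O$ be a neighbourhood of $D_p$, and write $p=p^-\cdot\ell_2$. The letter balls are disjoint, null and dense, so every neighbourhood of $D_{\ell_2}$ contains another one. Hence $D_{p^-\cdot\ell}\subset O$ for some letter $\ell\ne\ell_2$. The word $p^-\cdot\ell\cdot\ell_3$ is a product of elements of $\cE$, so $\mu(O)>0$.
\end{proof}

\subsection{Proof of Theorem \ref{th-main}}\

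Necessity is Theorem \ref{th-inv}. We prove sufficiency in four steps.

{\bf Step 1.} Conjugate the two systems of embeddings.

Fix an orientation-preserving homeomorphism $H_0:D\to D'$. If $p$ and $q$ have the same label, then $h_{p,q}=\psi'_qH_0\psi_p^{-1}$ preserves orientation. Let $p\mapsto p'$ and $H$ be given by Theorem \ref{th-match}. Put $\phi_0=H_0$ and
$$\phi_{j+1}=\begin{cases}\psi'_{p'}\,\phi_j\,\psi_p^{-1}&\text{on }D_p,\ p\in\cP;\\H&\text{elsewhere.}\end{cases}$$
By induction, each $\phi_j$ equals $H_0$ on $\partial D$. It is a homeomorphism, since both packings are null.

For $i\ge j$, the maps $\phi_i$ and $\phi_j$ differ only inside the balls $D_{p_1\cdots p_j}$, and both send such a ball onto $D'_{p_1'\cdots p_j'}$. So $\phi_j$ and $\phi_j^{-1}$ converge uniformly. The limit $\phi:D\to D'$ is a homeomorphism with
\begin{equation}\label{eq-phi}
\phi\circ\psi_p=\psi'_{p'}\circ\phi\quad\text{and}\quad|p|=|p'|\qquad\text{for all }p\in\cP.
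\end{equation}
We extend $p\mapsto p'$ to an isomorphism $\cV\to\cV'$.

{\bf Step 2.} Define $X'$ and $Y'$.

Some admissible block $e_{-j}\cdots e_j$ satisfies $\bigcap_{|i|\le j}f^{-i}R_{e_i}\subset\Int R_{e_0}$. Every admissible block occurs in an element of $b\cdot\cW\cdot\cK\subset\cV$. So we can choose $v_0\in\cV$ such that $v_0$ contains such a block for $f$, and $v_0'$ contains such a block for $g$.

Let $\Omega\subset\cP^{\N}$ be the set of sequences $\mathbf p=(p_1,p_2,\dots)$ in which $v_0$ occurs infinitely often as a product $p_{j+i}\cdots p_{j+1}$. Let $\omega(\mathbf p)$ be the sequence of symbols formed by the blocks $p_1,p_2,\dots$ in time order. Define
$$J(y,\mathbf p)=\langle y,\omega(\mathbf p)\rangle,\qquad\cM=J(D\times\Omega),\qquad X'=\bigcup_{n\in\Z}f^n\cM,$$
and put $\cM^\circ=J(\Int D\times\Omega)$. Define $J'$, $\cM'$ and $Y'$ from the sequences $\mathbf p'=(p_1',p_2',\dots)$, $\mathbf p\in\Omega$. By \eqref{eq-return},
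\begin{equation}\label{eq-first}
f^{|p_1|}J(y,\mathbf p)=J(\psi_{p_1}y,\sigma\mathbf p)\in\cM^\circ.
\end{equation}
So every orbit in $X'$ visits $\cM^\circ$ at arbitrarily late times.

Every orbit in $X'$ also visits the interior of a rectangle at arbitrarily late times. By \eqref{eq-bdry}, it never meets $\partial^s\cR$. Since $D\subset\Int S$, it follows that $\cM\subset\Int R_1$. By \eqref{eq-bdry} again, the forward orbit of a point of $X'\cap\Int R_1$ avoids all boundaries. Such a point therefore has a unique forward itinerary, and each finite part of this itinerary is locally constant.

{\bf Claim.}
\begin{enumerate}
\item[(i)] Formula \eqref{eq-first} describes the first return to $\cM$.
\item[(ii)] $\cM^\circ$ is open in $X'$.
\item[(iii)] $J:D\times\Omega\to\cM$ is a homeomorphism.
\end{enumerate}

\begin{proof}[Proof of the Claim]
(i) Let $x=J(y,\mathbf p)$, and suppose that $f^nx\in\cM$ with $0<n<|p_1|$. The first $n$ symbols of the itinerary form a block $v\in\cW$ with $\psi_v(y)\in D$. So $v\in\cU$. This block is followed by the block of some $q\in\cP$, and then by $a$. For large $j$ we thus have $p_j\cdots p_1=w\cdot q\cdot v$ with $w\in\cW$, and $w\in\cU$ by \eqref{eq-cancel}. So in the word $p_j\cdots p_1$ an occurrence of a member of $\cK$ ends strictly inside $p_1$. This contradicts Proposition \ref{prop-equal}(1).

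(ii) Let $x=J(y,\mathbf p)\in\cM^\circ$, and let $\bar x\in X'$ be close to $x$. Then $\rho(\bar x)\in\Int D$, and the itinerary of $\bar x$ begins with $p_1$ followed by $a$. Choose $n>|p_1|$ with $f^n\bar x\in\cM$. As in (i), the first $n$ symbols of this itinerary form a word $v\in\cU$. By \eqref{eq-cancel}, $v\in\cU\cdot p_1\subset\cV$. So $v$ is a product of elements of $\cP$, and $\bar x\in\cM^\circ$.

(iii) The map $J$ is continuous. We recover $y$ as $\rho(x)$. By (i), we recover $\mathbf p$ from the itinerary and the return times. So $J$ is injective. By (ii) and \eqref{eq-first}, a point of $\cM$ close to $x=J(y,\mathbf p)$ returns to $\cM$ at time $|p_1|+\dots+|p_j|$, after following the same itinerary as $x$. Since $\cV$ is free, its first $j$ return words are $p_1,\dots,p_j$. So $J^{-1}$ is continuous.
\end{proof}

In particular $\cM$ is an injective continuous image of a Borel set. So $X'$ is Borel, and likewise $Y'$.

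{\bf Step 3.} Define the conjugacy.

For $x\in X'$, choose $n$ with $f^nx=J(y,\mathbf p)\in\cM$, and set
$$\Phi(x)=g^{-n}J'(\phi(y),\mathbf p').$$
By (i), \eqref{eq-phi} and \eqref{eq-first}, this does not depend on $n$. Clearly $\Phi f=g\Phi$. We may take $n$ with $f^nx\in\cM^\circ$, and then (ii) and (iii) show that $\Phi$ is continuous at $x$. Exchanging $f$ and $g$ gives a continuous inverse. So $\Phi:X'\to Y'$ is a topological conjugacy.

{\bf Step 4.} Estimate the discarded sets.

Fix $p\in\cP$. Let $B$ be the block consisting, in time order, of $b$, $v_0$, $p$ and $a$. We show that $x=\langle y,\omega\rangle$ lies in $X'$ whenever $B$ occurs infinitely often in $\omega$.

Choose occurrences that do not overlap. Let $n_1<n_2<\cdots$ be the times at which their copies of $v_0$ begin. Then $f^{n_i}x=\langle y_i,\sigma^{n_i}\omega\rangle$ with $y_i\in\psi_b(S)\subset D$. So the block $w_i$ of $\omega$ from time $n_i$ to time $n_{i+1}-1$ belongs to $\cU$. By \eqref{eq-cancel}, $w_i\in\cU\cdot p\cdot v_0\subset\cV\cdot v_0$. Hence $f^{n_1}x\in\cM$.

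It follows that $X\setminus X'\subset\bigcup_jE_j$, where $E_j$ consists of the points $\langle y,\omega\rangle$ such that $\omega$ avoids $B$ after time $j$. The number of blocks of length $n$ that avoid $B$ is $O(\lambda_0^n)$ for some $\lambda_0<\lambda$. So for each $\varepsilon>0$, the set $E_j$ is covered by $O_{j,\varepsilon}(\lambda_0^n)$ balls $B_n(\cdot,\varepsilon)$. Therefore
$$h^B(X\setminus X')\le\log\lambda_0<h(f).$$
The same argument applies to $Y\setminus Y'$. This proves Theorem \ref{th-main}.\qed

\begin{remark}
For any countable cover $Z\subset\bigcup_jE_j$, the packing entropy of $Z$ lies between $h^B(Z)$ and the supremum of the upper capacity entropies of the $E_j$ (see \cite{FH} and \cite[Section 2]{DZZ}). By Step 4, the classification is unchanged if the discarded sets are required to have smaller packing entropy.
\end{remark}

\section{Entropy-conjugacy for certain automorphisms}

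For a hyperbolic toral automorphism $A$, the number $k(A)$ counts the eigenvalues inside the unit circle, with multiplicity. Their product is $\tau(A)e^{-h(A)}$. So the classification takes the following form. Two such automorphisms with $k\ge2$ are entropy-conjugate exactly when they have the same number of contracting eigenvalues and the same product of these eigenvalues. When $k=1$, they are entropy-conjugate exactly when they are conjugate in $GL_d(\Z)$.

\subsection{Products}\

The matrices
$$A=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad B=\begin{pmatrix}6&-1\\1&0\end{pmatrix}$$
have the same eigenvalues, but only $A$ is the identity modulo $2$. So they are not entropy-conjugate. On the other hand, $A\times A$ and $B\times B$ are entropy-conjugate, although reduction modulo $2$ shows that they are not topologically conjugate.

\subsection{Tori of different dimensions and time reversal}\

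Let $C$ be the companion matrix of $x^3-x-1$, with real eigenvalue $\beta>1$. Both $C^2$ on $\T^3$ and $C^{-1}\times C^{-1}$ on $\T^6$ have two contracting eigenvalues, with product $\beta^{-2}$. So they are entropy-conjugate. Their inverses have stable dimensions $1$ and $4$, and are not entropy-conjugate.

\subsection{Nilmanifolds}\

The Anosov automorphism of a non-toral six-dimensional nilmanifold described in \cite{Sm} has eigenvalues $\alpha^{\pm1},\alpha^{\pm2},\alpha^{\pm3}$, where $\alpha=2+\sqrt3$. It is entropy-conjugate to the automorphism $A_0\times A_0^2\times A_0^3$ of $\T^6$, where $A_0\in SL_2(\Z)$ has trace $4$.

\appendix

\section{Proof of Lemma \ref{lem-cut}}

By (T-4) we may assume that $\nu$ is a constant multiple of Lebesgue measure on each of $Q^-$ and $Q^+$, with $\nu(Q^-)=\alpha$. All further homeomorphisms will preserve $\nu$. We always write $Z_t$ for the current positions of the points. They continue to equidistribute to $\nu$, so the errors $e_t=|Z_t\cap Q^-|-a_t$ always satisfy $e_t/c_t\to0$.

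We use two elementary facts. After rescaling the coordinate normal to $\Gamma$ on one side, $\nu$ is locally a multiple of Lebesgue measure. So a point can be moved to any nearby point by a small $\nu$-preserving twist with small support. Since $k\ge2$, this has two consequences.
\begin{enumerate}
\item[(a)] Let $O\subset\Int Q$ be open and connected. The $\nu$-preserving homeomorphisms with compact support in $O$ act transitively on $r$-tuples of distinct points of $O$, for every $r$.
\item[(b)] Let $Y\subset Q$ be compact. Consider the Polish group of $\nu$-preserving homeomorphisms that fix every point outside $\Int Y$. By Baire's theorem, a generic element sends none of the countably many marked points of $\Int Y$ into $\Gamma$.
\end{enumerate}
By (b) with $Y=Q$, we may assume that no marked point lies on $\Gamma$.

Put $B_0=\Int Q$. Choose disjoint open Euclidean balls $B_1,B_2,\ldots\subset\Int Q$, centred on $\Gamma$, with diameters tending to $0$. Let
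$$\varepsilon_j=\tfrac15\min\{\nu(B_j\cap Q^-),\ \nu(B_j\cap Q^+)\}.$$
We construct integers $1=N_0<N_1<\cdots$ and homeomorphisms $T_j$ with compact support in $B_j$. Before $T_j$ is applied, the following will hold.
\begin{enumerate}
\item[(A-1)] No marked point lies on $\Gamma$, and $e_t=0$ for $t<N_j$.
\item[(A-2)] For each $t\ge N_j$, the error $e_t$ can be removed by moving some points of $Z_t\cap B_j$ across $\Gamma$.
\end{enumerate}
For $j=0$ these hold because $0\le a_t\le|Z_t|$.

Assume them for $j$. Choose $N_{j+1}>N_j$ so that for $t\ge N_{j+1}$,
$$|e_t|\le\varepsilon_{j+1}c_t,\qquad|Z_t\cap B_{j+1}\cap Q^\pm|\ge4\varepsilon_{j+1}c_t.$$
By (A-2), select a finite set $A\subset B_j$ of marked points whose crossing removes the errors for $N_j\le t<N_{j+1}$. Since $k\ge2$, there is a connected finite union $\Lambda\subset B_j$ of polygonal arcs that contains $A$, meets both sides of $\Gamma$, and contains no other marked point. We have $\nu(\Lambda)=0$.

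By weak convergence, a small neighbourhood of $\Lambda$ contains at most $\varepsilon_{j+1}c_t$ points of $Z_t$ for all large $t$. Shrinking it to deal with the finitely many remaining $t$, we obtain a connected open set $O$ with $\Lambda\subset O\subset B_j$ such that
$$O\cap\bigcup_{t<N_{j+1}}Z_t=A,\qquad|O\cap Z_t|\le\varepsilon_{j+1}c_t\quad\text{for }t\ge N_{j+1}.$$
By (a) and (b), there is a $\nu$-preserving homeomorphism $T_j$ with compact support in $O$ that moves each point of $A$ across $\Gamma$ and puts no marked point on $\Gamma$. After it is applied, (A-1) holds for $j+1$. For $t\ge N_{j+1}$ we then have $|e_t|\le2\varepsilon_{j+1}c_t$, while each half of $B_{j+1}$ contains at least $3\varepsilon_{j+1}c_t$ points of $Z_t$. So (A-2) holds for $j+1$.

The maps $T_j$, $j\ge1$, have disjoint supports with diameters tending to $0$. Hence $T=\lim_jT_j\cdots T_1T_0$ is a $\nu$-preserving homeomorphism that fixes $\partial Q$. Each marked point is moved only finitely often, so (A-1) gives the conclusion of the lemma.\qed

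\begin{thebibliography}{99}

\bibitem{AM} R. L. Adler and B. Marcus, \emph{Topological entropy and equivalence of dynamical systems}, Mem. Amer. Math. Soc. 219 (1979).

\bibitem{AW} R. L. Adler and B. Weiss, \emph{Entropy, a complete metric invariant for automorphisms of the torus}, Proc. Nat. Acad. Sci. U.S.A. 57 (1967), 1573--1576.

\bibitem{AP} S. Alpern and V. S. Prasad, \emph{Typical Dynamics of Volume Preserving Homeomorphisms}, Cambridge Univ. Press, 2000.

\bibitem{Ar} S. Armentrout, \emph{Cellular decompositions of 3-manifolds that yield 3-manifolds}, Mem. Amer. Math. Soc. 107 (1971).

\bibitem{B1} R. Bowen, \emph{Topological entropy for noncompact sets}, Trans. Amer. Math. Soc. 184 (1973), 125--136.

\bibitem{B2} R. Bowen, \emph{Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BBG} M. Boyle, J. Buzzi and R. G\'omez, \emph{Almost isomorphism for countable state Markov shifts}, J. Reine Angew. Math. 592 (2006), 23--47.

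\bibitem{BBM} M. Boyle, J. Buzzi and K. McGoff, \emph{Bowen's entropy-conjugacy conjecture is true up to finite index}, Proc. Amer. Math. Soc. 143 (2015); arXiv:1310.2740.

\bibitem{Bu} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997), 125--161.

\bibitem{Ca} J. W. Cannon, \emph{A positional characterization of the $(n-1)$-dimensional Sierpi\'nski curve in $S^n$ $(n\ne4)$}, Fund. Math. 79 (1973), 107--112.

\bibitem{Da} R. J. Daverman, \emph{Decompositions of Manifolds}, Academic Press, 1986.

\bibitem{DZZ} D. Dou, D. Zheng and X. Zhou, \emph{Packing topological entropy for amenable group actions}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{FJ} F. T. Farrell and L. E. Jones, \emph{Markov cell structures near a hyperbolic set}, Mem. Amer. Math. Soc. 491 (1993).

\bibitem{FH} D.-J. Feng and W. Huang, \emph{Variational principles for topological entropies of subsets}, J. Funct. Anal. 263 (2012), 2228--2254.

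\bibitem{Fr} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 61--93.

\bibitem{GO} L. J. Guibas and A. M. Odlyzko, \emph{String overlaps, pattern matching, and nontransitive games}, J. Combin. Theory Ser. A 30 (1981), 183--208.

\bibitem{Ho} M. Hochman, \emph{Isomorphism and embedding of Borel systems on full sets}, Acta Appl. Math. 126 (2013), 187--201.

\bibitem{Ki} R. C. Kirby, \emph{Stable homeomorphisms and the annulus conjecture}, Ann. of Math. 89 (1969), 575--582.

\bibitem{Ma} R. Ma\~n\'e, \emph{Expansive homeomorphisms and topological dimension}, Trans. Amer. Math. Soc. 252 (1979), 313--319.

\bibitem{Mo} E. E. Moise, \emph{Geometric Topology in Dimensions 2 and 3}, Springer, 1977.

\bibitem{Ne} S. E. Newhouse, \emph{On codimension one Anosov diffeomorphisms}, Amer. J. Math. 92 (1970), 761--770.

\bibitem{OU} J. C. Oxtoby and S. M. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941), 874--920.

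\bibitem{Pr} F. Przytycki, \emph{Construction of invariant sets for Anosov diffeomorphisms and hyperbolic attractors}, Studia Math. 68 (1980), 199--213.

\bibitem{Qu} F. Quinn, \emph{Ends of maps. III: Dimensions 4 and 5}, J. Differential Geom. 17 (1982), 503--521.

\bibitem{RL} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems 27 (2007), 595--636.

\bibitem{Si} L. C. Siebenmann, \emph{Approximating cellular maps by homeomorphisms}, Topology 11 (1972), 271--294.

\bibitem{Sm} S. Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967), 747--817.

\bibitem{Wh} G. T. Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. 45 (1958), 320--324.

\end{thebibliography}

\end{document}
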